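\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\hit}{hit}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\opt}{opt}
\newcommand{\sug}{\textsc{Strong Unique Games}}
\newcommand{\ug}{\textsc{Unique Games}}
\newcommand{\oct}{\textsc{Odd Cycle Transversal}}
\newcommand{\vmc}{\textsc{Vertex Multicut}}

\title{Nearly Tight Approximation Bounds for Strong Unique Games,\\
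Vertex Multicut and Odd Cycle Transversal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \sug{} one deletes as few vertices as possible from a unique game so that the
remaining game is satisfiable. Ghoshal and Louis approximated this problem within
$\tilde O(k^2)\sqrt{\log n}$, where $n$ is the number of vertices and $k$ is the
alphabet size. We determine its approximability up to a factor $(\log n)^{o(1)}$.
We give an $O(\log n)$-approximation with no dependence on $k$. We also show that
no polynomial time algorithm achieves the ratio $(\log n)^{1-\e}$ for any $\e>0$,
even when $k\le\log n$, unless NP has randomized subexponential time algorithms.

For such alphabets, edge deletion can be approximated within
$O(\sqrt{\log n\log\log n})$, so vertex deletion is strictly harder. The same
reduction gives $(\log n)^{1-\e}$ hardness for \vmc{} in undirected graphs. This
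shows that the exponent in the classical region growing bound $O(\log n)$ is
optimal.

For \oct{} and \textsc{Min 2CNF Deletion} we prove $(\log n)^{1/2-\e}$ hardness
under the same assumption, matching the exponent of the $O(\sqrt{\log n})$
algorithms of Agarwal, Charikar, Makarychev and Makarychev. None of the lower
bounds uses the Unique Games Conjecture.
\end{abstract}

\section{Introduction}

A unique game consists of a graph $(V,E)$, an alphabet $[k]$, and a bijection
$\pi_{uv}=\pi_{vu}^{-1}$ of $[k]$ for every edge. A labeling $\sigma$ satisfies
the edge $uv$ if $\pi_{uv}(\sigma(u))=\sigma(v)$. An unsatisfiable game can be
repaired by removing edges, which is the minimization version of \ug. It can also
be repaired by removing vertices.

\begin{problem}[\sug]
Given a unique game on $n$ vertices with vertex weights $w_v\ge0$, find a set
$D\subseteq V$ of least weight such that some labeling satisfies every edge with
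both ends outside $D$. We write $\opt$ for this weight.
\end{problem}

The vertex version appears in the work of Khot and Regev \cite{KR08}, and
Ghoshal and Louis \cite{GL21} began the study of its approximability. They gave
an algorithm with ratio $\tilde O(k^2)\sqrt{\log n}$. For graphs of bounded
degree they gave a second algorithm and a lower bound under the Unique Games
Conjecture, which indicated that deleting vertices may be harder than deleting
edges. Their bounds leave a large gap. The ratio above is trivial once $k$ is a
power of $n$, and their lower bound does not grow with $n$. We close this gap up
to lower order terms in the exponent of $\log n$.

\subsection{Our results}

Our algorithmic result removes the alphabet size from the ratio.

\begin{theorem}\label{thm:alg}
There is a randomized algorithm with running time polynomial in $n$, $k$ and the
length of the weights that returns a solution to \sug{} of expected weight
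$O(\log n)\cdot\opt$.
\end{theorem}

Thus, if a $1-\e$ fraction of the vertices induces a satisfiable game, we can
find a satisfiable induced game on a $1-O(\e\log n)$ fraction, whatever the
alphabet. Our lower bounds use the following standard assumption, which is also
the one used in \cite{Kho06}.

\begin{assumption}\label{ass}
$\mathrm{NP}\not\subseteq\bigcap_{\beta>0}\mathrm{BPTIME}(2^{N^\beta})$.
\end{assumption}

\begin{theorem}\label{thm:sug}
Under Assumption~\ref{ass}, for every $\e>0$, no randomized polynomial time
algorithm approximates \sug{} within $(\log n)^{1-\e}$. This holds for unweighted
instances with $k\le\log_2n$.
\end{theorem}

Edge deletion has an $O(\sqrt{\log n\log k})$-approximation \cite{CMM06}.
Theorem~\ref{thm:sug} therefore separates the two problems, as anticipated in
\cite{GL21}. It also shows that the polynomial factor in $k$ in the ratio of
\cite{GL21} cannot be replaced by a polylogarithmic one.

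In \vmc{} we are given an undirected graph and pairs of terminals, and we delete
the fewest vertices needed to separate every pair. Region growing gives an
$O(\log n)$-approximation \cite{GVY96}.

\begin{theorem}\label{thm:vmc}
Under Assumption~\ref{ass}, for every $\e>0$, no randomized polynomial time
algorithm approximates \vmc{} within $(\log n)^{1-\e}$. This holds whether or not
terminals may be deleted.
\end{theorem}

\subsubsection*{Odd cycle transversal}

\oct{} asks for the fewest vertices whose removal leaves a bipartite graph. It is
the case $k=2$ of \sug{} in which all constraints are disequalities. It has an
$O(\sqrt{\log n})$-approximation, as does \textsc{Min 2CNF Deletion}
\cite{ACMM05}.

\begin{theorem}\label{thm:oct}
Under Assumption~\ref{ass}, for every $\e>0$, no randomized polynomial time
algorithm approximates \oct{} or \textsc{Min 2CNF Deletion} within
$(\log n)^{1/2-\e}$.
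\end{theorem}

So the optimal exponent of $\log n$ for \sug{} is $1/2$ for two labels and $1$
for unrestricted alphabets. We do not determine the lower order factors, and our
reductions do not give NP-hardness. They also do not apply to the edge versions
of \textsc{Multicut} and \textsc{Min UnCut}.

\subsection{Related Work}

\paragraph{Unique Games.}
Gupta and Talwar \cite{GT06} approximate edge deletion within $O(\log n)$ by
decomposing the graph into balls and propagating a random label from each center.
Theorem~\ref{thm:alg} is a vertex analogue of their result. Vertex deletion has
been studied in parameterized complexity under the name \textsc{Node Unique Label
Cover}, using relaxations rooted at one labeled vertex \cite{IWY16}. Lee and
Wahlstr\"om \cite{LW20} use rooted relaxations to obtain a logarithmic
approximation for cleaning biased graphs. This covers games in which a group acts
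on itself, but not arbitrary bijections.

\paragraph{Hardness of approximation.}
The Unique Games Conjecture excludes constant factors for \oct{} \cite{BK09} and
for \textsc{Multicut} \cite{CKKRS06}. A quantitative strengthening of it gives
$\Omega(\sqrt{\log\log n})$ hardness for the latter. Recent preprints announce a
proof of the conjecture, and NP-hardness of every constant factor for
\textsc{Min UnCut} \cite{OAI26a,OAI26b}. We do not use these preprints. Our only
hardness input is Khot's quasi-random PCP \cite{Kho06}.

\paragraph{Small-set expansion.}
Connections between \sug{} and small-set vertex expansion were developed in
\cite{GL21,GL24}. Our reduction labels a set of points by one of its members.
This idea comes from the reduction of Raghavendra and Steurer from small-set
expansion to \ug{} \cite{RS10}. One intermediate step
(Proposition~\ref{prop:biclique}) is a biclique gap that Manurangsi \cite{Man17}
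obtained from the Small Set Expansion Hypothesis. We derive it from \cite{Kho06}
instead.

\paragraph{Hypergraph labeling.}
Mirzakhani and Vondr\'ak \cite{MV15} used Sperner colorings to obtain a gap of
$k-1$ for labeling hypergraphs with lists of colors. The source of our linear gap
is similar. In a good solution many regions share one boundary, and a rounding
procedure cannot arrange this.

\section{Overview}

\subsection{Approximation algorithm for \sug}

A vertex with many neighbors may receive many conflicting labels. A relaxation
that charges each conflict separately loses a factor of $k$. Our linear program
instead has a separate length function for every root $c$ and root label $i$. It
represents the deletion probabilities conditioned on $c$ having label $i$. Under
these lengths, every ball of radius less than $1/2$ around $c$ is satisfiable.

We first cut the graph into clusters of small radius in the unconditioned
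lengths, which costs a factor $O(\log n)$. Within a cluster we repeatedly draw a
root label and remove a conditioned ball. Each draw captures any given vertex
with probability at least $1/2$, so this stage costs only a constant factor.

\subsection{Hardness of approximating \sug}

Fix a ground set $X$ and a distribution over subsets of $X$, which we call
\emph{hubs}. The vertices of our game are subsets of $X$ of size about $P$, and a
label selects one member. For each $P$-set $U$ and hub $H$, a deletable vertex
tests that adding any single point of $H$ to $U$ leaves the selection unchanged.

Suppose some set $A\subseteq X$ of density slightly above $1/P$ meets only about
a $1/P$ fraction of the hubs. Selecting the first member that lies in $A$ then
fails about a $1/P$ fraction of the tests. Conversely, a counting argument shows
that every selection rule can be upset, for half of the sets $U$, by an
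$\Omega(1/P)$ fraction of the points. If every set of that density meets many
hubs, then many tests fail. The gap is almost $P$, while
$\log n\approx P\log|X|$.

For \oct{} the points carry signs and the label is a single sign. A majority vote
is now a legal strategy, and it fails about a $1/\sqrt P$ fraction of the tests.
An isoperimetric inequality shows that no strategy does much better, which gives
the gap $\sqrt P$.

\subsection{Hardness of hub expansion}

It remains to make the two cases above hard to distinguish. We start from the
small constant gap in Khot's PCP. The minimum over $A$ of the fraction of hubs
meeting $A$, divided by the square root of the density of $A$, is multiplicative
under products. So its gap can be made any constant. The signed construction
turns this into a large gap for balanced cuts. Concentration of measure turns
that into a near-perfect gap for sets of density $1/2$, and a final product moves
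it to density about $1/P$. The final product has only $O(\log P)$ factors. Hence
$\log|X|$ is negligible compared with $P$, which is why the exponents are tight.

\part{Approximation Algorithms}

\section{Approximation Algorithm for \sug}

Given lengths $z_v\ge0$, the length of a walk is the sum of the lengths of its
vertices, counted with multiplicity and including both ends. Let $d_z(u,v)$ be
the least length of a walk from $u$ to $v$. A closed walk from $c$ \emph{moves}
the label $i$ if the composition of the bijections along it does not fix $i$. We
solve the following linear program in nonnegative variables.
\begin{align}
\text{minimize}\quad & \textstyle\sum_v w_vz_v \notag\\
\text{subject to}\quad & \textstyle\sum_i x_{c,i}=1-z_c && \text{for all } c,
\label{lp1}\\
& \textstyle\sum_i z^{c,i}_v\le z_v && \text{for all } c,v, \label{lp2}\\
& \textstyle\sum_{v\in W} z^{c,i}_v\ge x_{c,i}
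&& \text{for all $c,i$ and closed walks $W$ from $c$ that move $i$.} \label{lp3}
\end{align}
This is a relaxation. Given a solution, let $z_v$ indicate that $v$ is deleted,
let $x_{c,i}$ indicate that $c$ is kept with label $i$, and put
$z_v^{c,i}=x_{c,i}z_v$. If $c$ is kept with label $i$, then every walk that moves
$i$ contains a deleted vertex, so \eqref{lp3} holds.

The label extended graph has vertex set $V\times[k]$ and joins $(u,i)$ to
$(v,\pi_{uv}(i))$. Constraint \eqref{lp3} can be separated by computing shortest
paths in this graph from $(c,i)$ to the vertices $(c,j)$ with $j\ne i$. So the
program is solvable in polynomial time.

\subsection{Rounding the LP solution}

The first stage is standard region growing \cite{GVY96}. Its proof is in
Appendix~\ref{app:region}.

\begin{lemma}\label{lem:region}
In polynomial time one can delete vertices of weight $O(\log n)\sum_vw_vz_v$ and
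partition the rest into pairwise nonadjacent clusters. Each cluster $C$ has a
center $c$ with $d_z(c,v)\le1/16$ for all $v\in C$.
\end{lemma}

In the second stage we process each cluster $C$, with center $c$, in independent
rounds until all of its vertices are decided. The repetition is in the style of
Kleinberg and Tardos \cite{KT02}. Note that $z_c\le1/16$. One round is as
follows.

\begin{enumerate}
\item Draw a label $i$ with probability $x_{c,i}/(1-z_c)$. Put
$\ell_v=z_v^{c,i}/x_{c,i}$ and $\Delta(v)=d_\ell(c,v)$, where distances are taken
in the original graph.
\item Draw $r$ uniformly from $[1/4,1/2)$.
\item Among the undecided vertices of $C$, \emph{accept} those with
$\Delta(v)\le r$ and \emph{delete} those with $\Delta(v)-\ell_v\le r<\Delta(v)$.
\item Label each accepted vertex by transporting $i$ along an $\ell$-shortest
walk from $c$.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:alg}}

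\paragraph{The accepted vertices induce a satisfied game.}
If $u$ is accepted and $v$ is a neighbor of $u$, then
$\Delta(v)-\ell_v\le\Delta(u)\le r$. So every undecided neighbor of $u$ in $C$ is
accepted or deleted in the same round. Hence vertices accepted in different
rounds are nonadjacent.

Let $uv$ be an edge whose ends are accepted in the same round. Follow the chosen
walk from $c$ to $u$, then the edge, then the chosen walk from $v$ back to $c$.
This closed walk has $\ell$-length $\Delta(u)+\Delta(v)<1$. By \eqref{lp3} it
fixes $i$, which says exactly that $uv$ is satisfied.

\paragraph{The deleted weight.}
By \eqref{lp1} and \eqref{lp2}, $\E\,\ell_v\le z_v/(1-z_c)\le2z_v$. Summing along
a $z$-shortest walk gives $\E\,\Delta(v)\le1/8$ for $v\in C$. By Markov's
inequality, an undecided vertex is accepted in a round with probability at least
$1/2$. It therefore takes part in at most two rounds in expectation, and
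$O(\log n)$ rounds suffice with high probability.

In each round that it enters, $v$ is deleted with probability at most
$4\,\E\,\ell_v\le8z_v$. The second stage thus deletes expected weight at most
$16\sum_vw_vz_v$. Together with Lemma~\ref{lem:region}, this proves the theorem.
\qed

\part{Hardness of Approximation}

\section{Preliminaries}

\subsection{Problem definitions}

\begin{definition}[Hub system]
A \emph{hub system} $\cS=(X,\nu)$ is a finite set $X$ together with an explicitly
listed distribution $\nu$ over subsets of $X$, called hubs. Let $\mu$ be the
uniform measure on $X$. For $A\subseteq X$ and $0<\alpha\le1$, put
\[
\hit(A)=\Pr_{H\sim\nu}[H\cap A\ne\emptyset],\qquad
\rho_\alpha(\cS)=\min_{A\ne\emptyset}\frac{\hit(A)}{\mu(A)^\alpha}.
\]
\end{definition}

Suppose we replace every point by the same number of copies, with each hub
containing all copies of its points. This does not change $\rho_\alpha$, nor the
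values $\mu(A)$ and $\hit(A)$ of the original sets. We may therefore enlarge $X$
whenever convenient.

Our starting point is the following consequence of Khot's quasi-random PCP. The
set $X$ is the set of proof locations and $Q$ is the set of queries.

\begin{theorem}[Khot \cite{Kho06}]\label{thm:khot}
For every $\beta>0$ there are an integer $d$, constants $0\le q_0<q_1\le1$, and a
bounded-error randomized reduction with running time $2^{O(N^\beta)}$, as
follows. It maps a SAT instance of size $N$ to a set $X$ and a distribution over
sets $Q$ of $d$ queries, each query uniformly distributed in $X$.
\begin{itemize}
\item {\bf YES:} If the instance is satisfiable, some $S\subseteq X$ with
$\mu(S)=1/2$ has $\Pr[Q\subseteq S]\ge q_1$.
\item {\bf NO:} Otherwise, every $S\subseteq X$ with $\mu(S)=1/2$ has
$\Pr[Q\subseteq S]\le q_0$.
\end{itemize}
\end{theorem}

Khot's values are $q_1=(1-O(1/d))2^{-(d-1)}$ and $q_0=2^{-d}+2^{-20d}$. We only
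need $q_1>q_0$. From now on we fix an output of this reduction, write
$M=2^{O(N^\beta)}$ for its size, and refer to its two cases as YES and NO.
Constants may depend on $\beta$ and on the accuracy parameters, but not on $N$.

\subsection{Products}

The product $\cS\times\cS'$ has ground set $X\times X'$ and hubs $H\times H'$,
with $H$ and $H'$ independent. Both $\mu$ and $\hit$ are multiplicative on
product sets.

\begin{lemma}\label{lem:product}
$\rho_\alpha(\cS\times\cS')=\rho_\alpha(\cS)\,\rho_\alpha(\cS')$.
\end{lemma}

\begin{proof}
Product sets give the upper bound. For the lower bound take
$A\subseteq X\times X'$ with fibers $A_x\subseteq X'$, and put
$f(x)=\mu'(A_x)^\alpha$. Averaging first over $H'$ gives
\[
\hit(A)=\E_H\hit'\Big(\bigcup_{x\in H}A_x\Big)
\ge\rho_\alpha(\cS')\,\E_H\max_{x\in H}f(x).
\]
By the layer cake formula and the triangle inequality in $L_{1/\alpha}(\mu)$,
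\[
\E_H\max_{x\in H}f(x)=\int_0^\infty\hit(\{f>s\})\,ds
\ge\rho_\alpha(\cS)\int_0^\infty\|\mathbf 1_{f>s}\|_{1/\alpha}\,ds
\ge\rho_\alpha(\cS)\,\|f\|_{1/\alpha}.
\]
Finally, $\|f\|_{1/\alpha}$ is the measure of $A$ raised to the power $\alpha$.
\end{proof}

\subsection{The signed lift}\label{sec:lift}

Let $\cS$ be a hub system, let $P\le|X|$, and put $p=P/|X|$. Equip
$\Omega=\{-1,0,1\}^X$ with the product measure in which each coordinate takes
each of the values $1$ and $-1$ with probability $p/2$. By the Chernoff bound, a
random $\omega$ has support larger than $2P$ with probability at most $e^{-P/3}$.

The \emph{star} $(\omega,H)$ consists of its \emph{center} $\omega$ and all
vectors obtained from $\omega$ by changing one coordinate that belongs to $H$. A
random star has independent $\omega$ and $H\sim\nu$. For $F:\Omega\to\{0,1\}$,
let $\cut(F)$ be the probability that $F$ is not constant on a random star.

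We use an isoperimetric inequality of a type due to Talagrand \cite{Tal93}; see
also Bobkov and G\"otze \cite{BG99}. Appendix~\ref{app:tal} contains a proof.
Here $\Var_xF(\omega)$ is the variance of $F$ when coordinate $x$ of $\omega$ is
resampled.

\begin{lemma}\label{lem:tal}
Every $\{0,1\}$-valued function $F$ on a finite product probability space
satisfies $\Var F\le\E\sqrt{\sum_x\Var_xF}$.
\end{lemma}

\begin{lemma}\label{lem:lift}
Every $F:\Omega\to\{0,1\}$ satisfies
$\cut(F)\ge\rho_{1/2}(\cS)\Var(F)/\sqrt P$.
\end{lemma}

\begin{proof}
Let $S_\omega$ be the set of coordinates whose change alone can alter
$F(\omega)$. Then
\[
\cut(F)=\E_\omega\hit(S_\omega)\ge\rho_{1/2}(\cS)\,\E_\omega\sqrt{\mu(S_\omega)}.
\]
If $x\notin S_\omega$ then $\Var_xF(\omega)=0$. In any case
$\Var_xF(\omega)\le p$, because the resampled coordinate is zero with probability
$1-p$. Thus $\sum_x\Var_xF(\omega)\le P\mu(S_\omega)$, and Lemma~\ref{lem:tal}
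completes the proof.
\end{proof}

\section{Hardness of Hub Expansion}

The main result of this section is the following.

\begin{theorem}\label{thm:hub}
For every $\e\in(0,1/10)$ with $1/\e$ an integer, and every sufficiently large
integer $P$, one can construct in time $M^{O(\log P)}$ a hub system $\cS$ with
$|X|\ge100P^2$ such that:
\begin{itemize}
\item {\bf YES:} Some $A\subseteq X$ has $\mu(A)\ge P^{-1+\e/2}$ and
$\hit(A)\le P^{-1+2\e}$.
\item {\bf NO:} Every $A\subseteq X$ has $\hit(A)\ge P^{-\e}\mu(A)^{\e}$.
\end{itemize}
\end{theorem}

\subsection{A large constant gap}

\begin{proposition}\label{prop:const}
For every $g>1$ there are constants $\delta,\rho>0$ and a hub system,
constructible in time $M^{O(1)}$, such that:
\begin{itemize}
\item {\bf YES:} Some $A$ has $\mu(A)=\delta$ and $\hit(A)\le\rho\sqrt\delta$.
\item {\bf NO:} $\rho_{1/2}\ge g\rho$.
\end{itemize}
\end{proposition}

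\begin{proof}
We may take $q_0$ and $q_1$ rational. Put $q=(q_0+q_1)/2$ and
$b=(q-q_0)/(d+1)^2$. On the set $X$ of Theorem~\ref{thm:khot}, let a hub be the
whole of $X$, a uniform singleton, or a query set $Q$, with probabilities
proportional to $1/2$, $1$ and $b$. Writing $Z=3/2+b$, every nonempty $A$
satisfies
\[
Z\hit(A)=\tfrac12+\mu(A)+b\Pr[Q\cap A\ne\emptyset].
\]
In the YES case, $A=X\setminus S$ has measure $1/2$ and
$Z\hit(A)\le1+b(1-q_1)$.

In the NO case, write $\mu(A)=1/2+t$. The complement of $A$ can be turned into a
set of measure $1/2$ by adding or removing measure $|t|$. Each query is uniform,
so $\Pr[Q\cap A=\emptyset]\le q_0+d|t|$. Therefore
\[
Z\hit(A)\ge1+t+b(1-q_0)-bd|t|.
\]
For $|t|\le1/2$ we have $\sqrt{1+2t}\le1+t-t^2/4$, and hence
\[
\sqrt{2\mu(A)}\,\big(1+b(1-q)\big)\le1+t-t^2/4+b(1-q)+b|t|.
\]
The right side of the first display exceeds the right side of the second by
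\[
b(q-q_0)-b(d+1)|t|+t^2/4\;\ge\;b(q-q_0)-b^2(d+1)^2=0.
\]
So $\rho_{1/2}\ge\rho_{\rm no}:=\sqrt2\,(1+b(1-q))/Z$ in the NO case. The YES set
has ratio at most $\rho_{\rm yes}:=\sqrt2\,(1+b(1-q_1))/Z<\rho_{\rm no}$.

Take the $T$-th power of the system, where $T$ is a constant with
$(\rho_{\rm no}/\rho_{\rm yes})^T\ge g$. By Lemma~\ref{lem:product}, the claim
holds with $\delta=2^{-T}$ and $\rho=\rho_{\rm yes}^T$.
\end{proof}

\subsection{A near-perfect gap at density one half}

\begin{proposition}\label{prop:biclique}
For every $\gamma>0$ there is a hub system, constructible in time $M^{O(1)}$,
such that:
\begin{itemize}
\item {\bf YES:} Some $A$ has $\mu(A)\ge1/2-\gamma$ and $\hit(A)\le1/2+\gamma$.
\item {\bf NO:} Every $A$ with $\mu(A)\ge\gamma$ has $\hit(A)\ge1-\gamma$.
\end{itemize}
\end{proposition}

The proof uses a concentration inequality for tuples of stars, which we prove by
Maurey's tensorization method \cite{Mau91}. For $T$-tuples $x,y$ of stars, let
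$D(x,y)$ be the number of indices $i$ for which the stars $x_i$ and $y_i$ are
disjoint.

\begin{lemma}\label{lem:conc}
Suppose that $0<h\le1$ and that
$\cut(F)\ge h\min(\Pr[F=0],\Pr[F=1])$ for every $F:\Omega\to\{0,1\}$. Let $A$ and
$B$ be sets of $T$-tuples of stars with $D(x,y)\ge r$ for all $x\in A$ and
$y\in B$. Then, for tuples of independent random stars,
$\Pr[A]\Pr[B]\le e^{-hr/4}$.
\end{lemma}

\begin{proof}
Put $\lambda=h/4$. We show that nonnegative functions $a,b$ on $T$-tuples satisfy
\begin{equation}\label{eq:tau}
a(x)b(y)\le e^{\lambda D(x,y)}\ \text{ for all }x,y
\quad\Longrightarrow\quad \E a\cdot\E b\le1.
\end{equation}
The lemma follows on taking $a=\mathbf 1_A$ and $b=e^{\lambda r}\mathbf 1_B$.

First let $T=1$. We may assume $a\not\equiv0$ and rescale so that $\max a=1$.
Define
\[
\phi(\omega)=\max\Big(-\lambda,\ \max_{x\ni\omega}\log a(x)\Big)\in[-\lambda,0].
\]
Then $a(x)\le e^{\phi(\omega)}$ for every $\omega\in x$. Also
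$b(y)\le e^{\lambda}$, and $b(y)\le1/a(x)$ whenever $x$ meets $y$. Hence
$b(y)\le e^{-\phi(\omega)}$ for every $\omega\in y$.

Let $m^-$ and $m^+$ be the minimum and maximum of $\phi$ on a random star with
center $\omega$. We have shown that
$\E a\cdot\E b\le\E e^{m^-}\cdot\E e^{-m^+}$. This product is unchanged when a
constant is added to $\phi$. So we may assume that $0$ is a median of
$\phi(\omega)$ and that $|\phi|\le\lambda$. Put $R=m^+-m^-$. Applying the
hypothesis to the level sets of $\phi$ gives
\[
\E R=\int_{-\infty}^\infty\cut(\mathbf 1_{\phi>s})\,ds\ge h\,\E|\phi(\omega)|.
\]
We have $e^t\le1+t+t^2$ for $|t|\le1$, and
$(m^\pm)^2\le\lambda(|\phi(\omega)|+R)$. Therefore
\[
\log\big(\E e^{m^-}\,\E e^{-m^+}\big)
\le-\E R+2\lambda\big(\E|\phi(\omega)|+\E R\big)
\le-\big(1-2\lambda/h-2\lambda\big)\E R\le0.
\]

For $T>1$, let $\bar a(x_1)$ and $\bar b(y_1)$ be the averages of $a$ and $b$ over
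the other coordinates. For fixed $x_1,y_1$, the induction hypothesis gives
$\bar a(x_1)\bar b(y_1)\le e^{\lambda D(x_1,y_1)}$. The case $T=1$ now proves
\eqref{eq:tau}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:biclique}]
It suffices to prove the statement with errors $O(\gamma)$. We choose a constant
$g$ large in terms of $\gamma$, apply Proposition~\ref{prop:const}, and form the
signed lift with a constant $P$ that is large in terms of $\gamma,g,\delta,\rho$.

\paragraph{Cuts in the lift.}
In the YES case, let $A_0$ be the set from Proposition~\ref{prop:const}. Put
$\Sigma(\omega)=\sum_{x\in A_0}\omega_x$ and $F=\mathbf 1_{\Sigma>0}$. Except with
probability $e^{-P\delta/8}$, the sum has at least $P\delta/2$ nonzero terms, and
their signs are uniform. So $\Pr[|\Sigma|\le2]\le C/\sqrt{P\delta}$ for an
absolute constant $C$. In particular $\Pr[F=1]\in[1/4,1/2]$. The function $F$ is
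constant on $(\omega,H)$ unless $H$ meets $A_0$ and $|\Sigma(\omega)|\le2$. These
two events are independent, so
\[
\cut(F)\le\eta:=C\rho/\sqrt P.
\]
In the NO case, Lemma~\ref{lem:lift} gives the hypothesis of
Lemma~\ref{lem:conc} with $h=g\rho/(2\sqrt P)\le1$. Thus $h/\eta=g/(2C)$.

\paragraph{The new system.}
Put $T=\lceil\gamma^4/\eta^2\rceil$ and $r=\gamma\sqrt T$. The points are the
$T$-tuples of stars, for now under the product measure. A random hub is
$\{x:D(x,y)\le r\}$, where $y$ is a random tuple.

\paragraph{Completeness.}
Let $K(x)$ count the stars of $x$ at whose center $F=1$, and let $J(x)$ count the
stars on which $F$ is not constant. If $D(x,y)\le r$, then
\[
|K(x)-K(y)|\le r+J(x)+J(y).
\]
By Markov's inequality, $\Pr[J>r]\le\eta\sqrt T/\gamma\le2\gamma$. The variable
$K$ is binomial with success probability in $[1/4,1/2]$, so it takes each value
with probability $O(1/\sqrt T)$. Let $\kappa$ be a median of $K$, and put
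$A=\{K\ge\kappa,\ J\le r\}$. Then $A$ has measure at least $1/2-2\gamma$, and
\[
\hit(A)\le\Pr[J>r]+\Pr[K\ge\kappa-3r]\le1/2+O(\gamma)+O(1/\sqrt T).
\]
The last term is $O(\gamma)$ when $P$ is large.

\paragraph{Soundness.}
Given $A$, let $B$ be the set of tuples $y$ whose hub misses $A$. By
Lemma~\ref{lem:conc},
\[
\Pr[A]\,(1-\hit(A))\le e^{-hr/4}\le e^{-g\gamma^3/(8C)}\le\gamma^2
\]
for our choice of $g$. So $\Pr[A]\ge\gamma$ implies $\hit(A)\ge1-\gamma$.

\paragraph{Size.}
Discard every tuple in which some center has support larger than $2P$. Since $T$
grows only linearly with $P$, the discarded measure is at most
$Te^{-P/3}\le\gamma$. Only $M^{O(1)}$ tuples remain. By rounding probabilities,
replace the measure by the uniform measure on a multiset of $M^{O(1)}$ remaining
tuples, at total variation distance $O(\gamma)$. Use this measure both for points
and for hub indices. All the bounds above change by $O(\gamma)$.
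\end{proof}

\subsection{Proof of Theorem~\ref{thm:hub}}

Choose a rational $\tau>0$, and put $\gamma=\tau^{1/\e}$. Take $\tau$ small enough
that
\[
1/2-\gamma\ge2^{-1-\e/2},\qquad 1/2+\gamma+\tau\le2^{-1+\e/2},\qquad
1-\gamma\ge2^{-\e}.
\]
Take the system of Proposition~\ref{prop:biclique}, and with probability $\tau$
replace the random hub by the whole ground set.

In the NO case, a set of measure at least $\gamma$ has $\hit\ge1-\gamma$. A
nonempty set $A$ of smaller measure has $\hit(A)\ge\tau\ge\mu(A)^\e$. Hence
$\rho_\e\ge2^{-\e}$. In the YES case, some set has measure at least $2^{-1-\e/2}$
and $\hit\le2^{-1+\e/2}$.

Now take the $T$-th power with $T=\lfloor(1-\e)\log_2P\rfloor$. In the NO case,
Lemma~\ref{lem:product} gives $\rho_\e\ge P^{-\e}$. In the YES case, the product
set has measure at least $P^{-(1-\e)(1+\e/2)}\ge P^{-1+\e/2}$, and its $\hit$ is
at most $2P^{-(1-\e)(1-\e/2)}\le P^{-1+2\e}$. Finally, duplicate points if needed
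so that $|X|\ge100P^2$. \qed

\section{Hub Expansion to \sug}\label{sec:sug}

\subsection{The reduction}

Take the system of Theorem~\ref{thm:hub} and put $k=P+1$. Each vertex below has
its own set of $k$ labels, which we identify with $[k]$ arbitrarily.

\begin{itemize}
\item Every $(P+1)$-subset $W$ of $X$ is a vertex of weight $1$, with label set
$W$.
\item Every $P$-subset $U$ of $X$ is a vertex of weight $1$, with label set
$U\cup\{\star\}$.
\item For every $P$-subset $U$ and hub $H$ there is a \emph{test} vertex $(U,H)$
of weight $\nu(H)/\binom{|X|}{P}$, with label set $U\cup\{\star\}$. It is joined
to $U$ by the identity. For each $x\in H\setminus U$, it is joined to $U+x$ by the
bijection that fixes $U$ and sends $\star$ to $x$.
\end{itemize}
We call the vertices of the first two kinds \emph{set vertices}. The tests have
total weight $1$.

\subsection{Completeness}

Let $A$ be the YES set. Order $X$ with the points of $A$ first, and label every
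set vertex by its first member. If $U$ meets $A$ and $H$ misses $A$, then all
neighbors of $(U,H)$ select the same member of $U$, and the test can be given
that label. Delete all other tests. Their weight is at most
\begin{equation}\label{eq:yes}
\hit(A)+(1-\mu(A))^P\le P^{-1+2\e}+e^{-P^{\e/2}}\le2P^{-1+2\e}.
\end{equation}

\subsection{Soundness}

Let $c$ be any labeling of the set vertices. For a $P$-set $U$, let $B_U$ be the
set of $x\notin U$ at which the selection is inconsistent:
\[
B_U=\begin{cases}
\{x\notin U: c(U+x)\ne c(U)\} & \text{if } c(U)\in U,\\
\{x\notin U: c(U+x)\ne x\} & \text{if } c(U)=\star.
\end{cases}
\]

\begin{lemma}\label{lem:select}
For every labeling $c$, at least half of the $P$-sets $U$ have
$\mu(B_U)\ge1/(10P)$.
\end{lemma}

\begin{proof}
Put $m=|X|$ and $\theta=1/(10P)$, and call $U$ \emph{stable} if
$|B_U|<\theta m$.

Suppose $U$ is stable and $c(U)=\star$. Then $c(U+x)=x$ for at least
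$m-P-\theta m\ge m/2$ points $x$. Each $(P+1)$-set $W$ arises in this way from at
most one $U$, namely $W-c(W)$. So the number of such $U$ is at most
\[
\frac2m\binom m{P+1}\le\frac2{P+1}\binom mP\le\frac14\binom mP.
\]

To count the other stable sets, for each $(P-1)$-set $V$ put
\[
G_V=\{x\notin V:\ V+x\text{ is stable and }c(V+x)=x\}.
\]
Let $x,x'\in G_V$ be distinct. The label $c(V+x+x')$ differs from at least one of
$x$ and $x'$. Hence $x'\in B_{V+x}$ or $x\in B_{V+x'}$. Counting pairs gives
$\binom{|G_V|}2\le|G_V|\,\theta m$, so $|G_V|\le2\theta m+1$. The number of stable
$U$ with $c(U)\in U$ is therefore
\[
\sum_V|G_V|\le\binom m{P-1}(2\theta m+1)
=\binom mP\frac{m/5+P}{m-P+1}\le\frac14\binom mP.\qedhere
\]
\end{proof}

Consider a solution in the NO case. If it deletes a set vertex, its weight is at
least $1$. Otherwise it labels all set vertices, and it must delete every test
$(U,H)$ for which $H$ meets $B_U$. By Lemma~\ref{lem:select} and
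Theorem~\ref{thm:hub}, its weight is at least
\begin{equation}\label{eq:no}
\E_U\hit(B_U)\ge\tfrac12P^{-\e}(10P)^{-\e}\ge P^{-2\e}/4.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:sug}}\label{sec:params}

By \eqref{eq:yes} and \eqref{eq:no}, the two cases differ by a factor
$\Omega(P^{1-4\e})$.

To remove the weights, let $n_0\ge2^P$ be the number of vertices. Round each
weight up to a multiple of $n_0^{-2}$. This adds at most $1/n_0$ to the optimum,
which is negligible. Replace a vertex of weight $jn_0^{-2}$ by $j$ nonadjacent
copies with the same constraints. If one copy survives, then all copies can be
kept with its label. So the optimum is simply multiplied by $n_0^2$.

The resulting number $n$ of vertices satisfies $k\le\log_2n$ and
$\log n=O(P\log P\log M)$. Choose $P=\lceil N^{\beta/\e}\rceil$. Since
$\log M=O(N^\beta)$, for large $N$ we get
\[
\log n\le P^{1+2\e}\le N^{2\beta/\e}.
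\]
The gap therefore exceeds $(\log n)^{1-7\e}$, and the reduction runs in time
$2^{O(N^{2\beta/\e})}$. A polynomial time algorithm with this ratio would decide
SAT with bounded error in time $2^{O(N^{2\beta/\e})}$. With $\e$ fixed, we may
take $\beta$ arbitrarily small, which contradicts Assumption~\ref{ass}. As $\e$
was arbitrarily small too, the theorem follows. \qed

\subsection{Proof of Theorem~\ref{thm:vmc}}

Use the same weighted graph and ignore the bijections. The terminal pairs are the
pairs of set vertices that are disjoint as subsets of $X$.

In the YES case, delete the same tests as before. All set vertices in a component
of the remaining graph select the same point, so no two of them are disjoint.
Thus \eqref{eq:yes} still bounds the optimum.

In the NO case, consider a multicut that deletes no set vertex. In each component
that contains a set vertex, fix one such vertex $W_0$. Every set vertex $W$ of
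that component meets $W_0$. Let $c(W)$ be the first point of $W\cap W_0$ in a
fixed order of $X$.

Let $U$ be a $P$-set, and let $W_0$ be the vertex fixed in its component. If
$x\notin W_0$ and $U+x$ lies in the component of $U$, then $c(U+x)=c(U)$. So for
every $x\in B_U\setminus W_0$, the vertices $U$ and $U+x$ lie in different
components. Hence $(U,H)$ is deleted whenever $H$ meets $B_U\setminus W_0$.

Since $|X|\ge100P^2$, Lemma~\ref{lem:select} gives
$\mu(B_U\setminus W_0)\ge1/(20P)$ for at least half of the sets $U$. The multicut
therefore has weight $\Omega(P^{-2\e})$.

Remove the weights as in Section~\ref{sec:params}, making all copies of a
terminal pair into terminal pairs, and choose the same parameters. The YES
solution deletes no terminal, and deleting a terminal costs $1$ in the weighted
instance. So both conventions on terminals are covered. \qed

\section{The \oct{} Problem}

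\begin{proof}[Proof of Theorem~\ref{thm:oct}]
Take the system of Theorem~\ref{thm:hub} and its signed lift with the same
parameter $P$. Construct the following graph.
\begin{itemize}
\item Every nonzero $\omega\in\Omega$ with support of size at most $2P+1$ is a
vertex of weight $1$. It is adjacent to $-\omega$.
\item For every $\omega$ with support of size between $2$ and $2P$, and every hub
$H$, there is a test vertex of weight $\Pr[\omega]\,\nu(H)$. It is adjacent to all
members of the star $(\omega,H)$.
\end{itemize}
The centers that have no tests carry probability $e^{-\Omega(P)}$. Deleting a set
of tests leaves a bipartite graph exactly when the remaining condition can be
met: the vectors have a two-coloring that gives $\omega$ and $-\omega$ opposite
colors and is constant on the star of every surviving test.

\paragraph{Completeness.}
Order $X$ with the YES set $A$ first, and color each vector by the sign of its
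first nonzero coordinate. This gives $\omega$ and $-\omega$ opposite colors. It
is constant on $(\omega,H)$ whenever $\omega$ has a nonzero coordinate in $A$ and
$H$ misses $A$. The other tests have weight at most
$\hit(A)+e^{-P\mu(A)}\le2P^{-1+2\e}$.

\paragraph{Soundness.}
Consider a solution that deletes only tests. Extend its coloring arbitrarily to a
function $F:\Omega\to\{0,1\}$. The measure on $\Omega$ is symmetric under
negation, so $\Pr[F=1]=1/2\pm e^{-\Omega(P)}$ and $\Var F\ge1/5$. In the NO case,
$\rho_{1/2}\ge\rho_\e\ge P^{-\e}$. By Lemma~\ref{lem:lift}, the deleted weight is
at least
\[
\cut(F)-e^{-\Omega(P)}\ge P^{-1/2-\e}/6.
\]
A solution that deletes a vector has weight at least $1$.

\paragraph{Putting things together.}
The gap is $\Omega(P^{1/2-3\e})$, and again $\log n=O(P\log P\log M)$. Remove the
weights and choose $P$ as in Section~\ref{sec:params}. The gap then exceeds
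$(\log n)^{1/2-5\e}$, and the same contradiction to Assumption~\ref{ass} follows.

For \textsc{Min 2CNF Deletion}, give each vertex $v$ of the unweighted graph two
variables $v_1,v_2$ and the clause $v_1\vee v_2$. For each edge $uv$ and each
$i\in\{1,2\}$, add $n+1$ copies of the clause $\neg u_i\vee\neg v_i$. An optimal
assignment satisfies all these copies, so it selects two independent sets and
pays for the vertices they leave uncovered. Its cost is therefore the size of a
minimum odd cycle transversal. The instance has polynomial size, so the lower
bound carries over.
\end{proof}

\begin{remark}
Assumption~\ref{ass} enters only through Theorem~\ref{thm:khot}. If the gap in
that theorem, or the gap in Proposition~\ref{prop:biclique}, is NP-hard, then we
can take $P=(\log N)^{O(1/\e)}$ and all our reductions run in quasi-polynomial
time.
\end{remark}

\begin{thebibliography}{CKKRS06}
\bibitem[ACMM05]{ACMM05} A. Agarwal, M. Charikar, K. Makarychev, Y. Makarychev.
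$O(\sqrt{\log n})$ approximation algorithms for Min UnCut, Min 2CNF Deletion, and
directed cut problems. STOC 2005.
\bibitem[BG99]{BG99} S. Bobkov, F. G\"otze. Discrete isoperimetric and
Poincar\'e-type inequalities. \emph{Probab. Theory Related Fields} 114, 1999.
\bibitem[BK09]{BK09} N. Bansal, S. Khot. Optimal long code test with one free
bit. FOCS 2009.
\bibitem[CKKRS06]{CKKRS06} S. Chawla, R. Krauthgamer, R. Kumar, Y. Rabani,
D. Sivakumar. On the hardness of approximating multicut and sparsest-cut.
\emph{Comput. Complexity} 15, 2006.
\bibitem[CMM06]{CMM06} E. Chlamtac, K. Makarychev, Y. Makarychev. How to play
unique games using embeddings. FOCS 2006.
\bibitem[GL21]{GL21} S. Ghoshal, A. Louis. Approximation algorithms and hardness
for strong unique games. SODA 2021. arXiv:2005.08918.
\bibitem[GL24]{GL24} S. Ghoshal, A. Louis. New approximation bounds for small-set
vertex expansion. SODA 2024. arXiv:2311.17001.
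\bibitem[GT06]{GT06} A. Gupta, K. Talwar. Approximating unique games. SODA 2006.
\bibitem[GVY96]{GVY96} N. Garg, V. Vazirani, M. Yannakakis. Approximate max-flow
min-(multi)cut theorems and their applications. \emph{SIAM J. Comput.} 25, 1996.
\bibitem[IWY16]{IWY16} Y. Iwata, M. Wahlstr\"om, Y. Yoshida. Half-integrality,
LP-branching, and FPT algorithms. \emph{SIAM J. Comput.} 45, 2016.
\bibitem[Kho06]{Kho06} S. Khot. Ruling out PTAS for graph min-bisection, dense
$k$-subgraph, and bipartite clique. \emph{SIAM J. Comput.} 36, 2006.
\bibitem[KR08]{KR08} S. Khot, O. Regev. Vertex cover might be hard to approximate
to within $2-\e$. \emph{J. Comput. System Sci.} 74, 2008.
\bibitem[KT02]{KT02} J. Kleinberg, \'E. Tardos. Approximation algorithms for
classification problems with pairwise relationships. \emph{J. ACM} 49, 2002.
\bibitem[LW20]{LW20} E. Lee, M. Wahlstr\"om. LP-branching algorithms based on
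biased graphs. Preprint, 2020.
\bibitem[Man17]{Man17} P. Manurangsi. Inapproximability of maximum edge biclique,
maximum balanced biclique and minimum $k$-cut from the small set expansion
hypothesis. ICALP 2017.
\bibitem[Mau91]{Mau91} B. Maurey. Some deviation inequalities. \emph{Geom. Funct.
Anal.} 1, 1991.
\bibitem[MV15]{MV15} M. Mirzakhani, J. Vondr\'ak. Sperner's colorings, hypergraph
labeling problems and fair division. SODA 2015.
\bibitem[OAI26a]{OAI26a} OpenAI. The Unique Games Theorem. Preprint,
github.com/openai/math, 2026.
\bibitem[OAI26b]{OAI26b} OpenAI. Constant-factor hardness of Min-UnCut. Preprint,
github.com/openai/math, 2026.
\bibitem[RS10]{RS10} P. Raghavendra, D. Steurer. Graph expansion and the unique
games conjecture. STOC 2010.
\bibitem[Tal93]{Tal93} M. Talagrand. Isoperimetry, logarithmic Sobolev
inequalities on the discrete cube, and Margulis' graph connectivity theorem.
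\emph{Geom. Funct. Anal.} 3, 1993.
\end{thebibliography}

\appendix
\part{Appendix}

\section{Proof of Lemma~\ref{lem:region}}\label{app:region}

Put $Z=\sum_vw_vz_v$. Pick any vertex $c$ of the current graph, and let $d(v)$ be
the distance from $c$ to $v$ in that graph. Assign to each $v$ reachable from $c$
the interval $I_v=[d(v)-z_v,\,d(v))$, and put
\[
\mathrm{vol}(r)=Z/n+\sum_vw_v\,\big|I_v\cap[0,r]\big|.
\]
This function is piecewise linear. Away from its breakpoints, its derivative at
$r$ is the weight of $\{v:r\in I_v\}$. Since
$\mathrm{vol}(1/16)\le(n+1)\,\mathrm{vol}(0)$, there is an $r\in(0,1/16)$ at which
this weight is at most $16\ln(n+1)\,\mathrm{vol}(r)$. We can find one by
examining the linear pieces.

Delete $\{v:r\in I_v\}$, and remove $\{v:d(v)\le r\}$ as a cluster with center
$c$. Every neighbor of the cluster in the current graph has been deleted.
Distances in the original graph are no larger than those in the current graph, so
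the radius bound holds.

Repeat on what remains. Each step removes $c$, so there are at most $n$ steps. A
vertex contributes to $\mathrm{vol}(r)$ only in the step that removes it. The
volumes therefore sum to at most $2Z$, and the deleted weight is at most
$32\ln(n+1)\,Z$. \qed

\section{Proof of Lemma~\ref{lem:tal}}\label{app:tal}

Put $I(t)=t(1-t)$. We prove by induction on the number $m$ of coordinates that
every $[0,1]$-valued function $f$ satisfies
\[
I(\E f)\le\E\sqrt{I(f)^2+\textstyle\sum_{i=1}^m\Var_if}.
\]
For Boolean $f$ this is the lemma, because then $I(f)=0$ and $I(\E f)=\Var f$.

For $m=1$, put $V=\Var f$. Then $I(\E f)=\E[I(f)+V]$. Since $2I(f)+V\le1$, we
have $I(f)+V\le\sqrt{I(f)^2+V}$, as required.

For $m>1$, let $g=\E_mf$ be the average over the last coordinate. The case $m=1$
and the convexity of the standard deviation give
\[
I(g)\le\E_m\sqrt{I(f)^2+\Var_mf},\qquad
\sqrt{\Var_ig}\le\E_m\sqrt{\Var_if}\quad(i<m).
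\]
By the convexity of the Euclidean norm,
\[
\sqrt{I(g)^2+\textstyle\sum_{i<m}\Var_ig}
\le\E_m\sqrt{I(f)^2+\textstyle\sum_{i\le m}\Var_if}.
\]
Take expectations and apply the induction hypothesis to $g$. \qed

\end{document}
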